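\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremnn}{Theorem}
\newtheorem{theoremalpha}{Theorem}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
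\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fpt}{fpt}

\begin{document}

\title{Birational Superrigidity in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In this paper we prove that every smooth Fano hypersurface of index one and dimension at least three is birationally superrigid, whatever the characteristic of the ground field. We reach the same conclusion for smooth complete intersections of index one whose dimension is large compared with their codimension. The proofs use neither resolution of singularities nor vanishing theorems of Kodaira type. They rest on a dimension count in the space of arcs, on the trace map of the Frobenius morphism, and on B\'ezout's theorem.

We work over an algebraically closed field $k$ of characteristic $p>0$. A \emph{divisor over} a variety $X$ is a prime divisor $E$ on a normal variety $W$ equipped with a birational morphism to $X$. When $X$ is normal and $K_X$ is $\QQ$-Cartier, the \emph{log discrepancy} of $E$ is
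\[ A(E) \ = \ 1+\ord_E(K_{W/X}), \]
and $X$ is \emph{terminal} if $A(E)>1$ for all exceptional $E$. A \emph{Mori fibre space} is a morphism $\phi:X'\lra T$ of normal projective varieties with $\phi_*\OO_{X'}=\OO_T$ and $\dim T<\dim X'$, such that $X'$ is $\QQ$-factorial and terminal, $-K_{X'}$ is $\phi$-ample, and the relative Picard number is one. A smooth Fano variety $X$ of Picard number one is \emph{birationally superrigid} if every birational map from $X$ to the total space of a Mori fibre space is an isomorphism.

Consider a smooth hypersurface $X\subset\PP^{n+1}$ of degree $n+1$. Over the complex numbers, its superrigidity was established by Iskovskikh and Manin \cite{IM} for $n=3$, and by Pukhlikov for $n=4$ \cite{Pu1} and for general $X$ of any dimension \cite{Pu2}. De Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM1} treated $n\le 11$, and de Fernex \cite{dF} settled all $n\ge 3$. Zhuang \cite{Zhuang} then found a simpler argument, which also covers smooth complete intersections of index one, codimension $r$ and dimension $n\ge 10r$. This history is surveyed in \cite{Ko}. The proofs that apply to every smooth $X$ of high dimension depend on Nadel's vanishing theorem, which is not available in characteristic $p$. Lifting $X$ to characteristic zero does not help, since a birational map need not lift with it. As far as we know, the question in characteristic $p$ has remained open. Our first result answers it.

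\begin{theoremalpha}\label{ThmA}
For every $n\ge 3$, every smooth hypersurface of degree $n+1$ in $\PP^{n+1}_k$ is birationally superrigid.
\end{theoremalpha}

\noindent There is no restriction on $p$. In particular $p$ may divide the degree, and the Gauss map may be inseparable. The theorem and its proof give the following.

\begin{corollaryalpha}\label{CorB}
Such a hypersurface is not ruled, and hence not rational. Its birational automorphisms are biregular, and they form a finite group.
\end{corollaryalpha}

Our second result is an analogue of Zhuang's theorem, with a larger constant.

\begin{theoremalpha}\label{ThmC}
Let $X\subset\PP^{n+r}_k$ be a smooth complete intersection of codimension $r$ with $\omega_X\cong\OO_X(-1)$. If $n\ge 250\,r$, then $X$ is birationally superrigid.
\end{theoremalpha}

Here is the argument for a hypersurface. By the Noether--Fano method, one has to exclude the existence of two forms $g_1,g_2$ of the same degree $m$, with no common component on $X$, and of a divisor $E$ over $X$, such that
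\[ t \ =_{\text{def}} \ \tfrac1m\min\{\ord_E(g_1),\ord_E(g_2)\} \ > \ A(E)-1. \]
A bound on multiplicities forces the center of $E$ to be a point $P$. Let $Y$ be a general hyperplane section through $P$. Intersecting a cylinder of arcs attached to $E$ with the arc space of $Y$, we obtain a valuation $v$ on $Y$ with $v(g_i)\ge mt$ and log discrepancy less than $t$. Next we apply the Frobenius trace to a large power of the ideal $(g_1,g_2)$. This produces forms $h_1,\dots,h_{n-3}$ of degree $n+1$, with $v(h_i)\ge t$, such that $P$ is an isolated zero of $g_1,g_2,h_1,\dots,h_{n-3}$ on $Y$. The valuation bounds the intersection multiplicity at $P$ from below, and B\'ezout's theorem bounds it from above:
\[ m^2(n-1)^{n-1} \ < \ \length\, \OO_{Y,P}/(g_1,g_2,h_1,\dots,h_{n-3}) \ \le \ m^2(n+1)^{n-2}. \]
These two bounds are incompatible for every $n\ge3$.

Several of the ingredients have earlier sources. The passage to a hyperplane section is due to Corti \cite{Co}, and arc spaces were brought to bear on this problem in \cite{dF}. The ideal containing the $h_i$ is a Frobenius counterpart of the multiplier ideal with doubled coefficient used in \cite{Zhuang}. There the contradiction comes from a bound on the colength of that ideal, supplied by Nadel's theorem. What is new here is that a bound on the degrees of its generators suffices, provided that $g_1$ and $g_2$ are kept among the equations. For Theorem~\ref{ThmC} we need one further idea, which is to compare the resulting inequalities on linear sections of two different dimensions.

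Section 1 contains the local results on arcs and on the Frobenius trace. In \S 2 we bound multiplicities on complete intersections, and prove the main numerical statement, Theorem~\ref{main}. The results announced above are deduced from it in \S 3.

\section{Arcs, valuations and the Frobenius trace}

Let $U$ be a smooth variety of dimension $n$. Write $J_M(U)$ for its space of $M$-jets, a smooth variety of dimension $n(M+1)$, and $J_\infty(U)$ for its space of arcs. A \emph{closed cylinder} $C\subseteq J_\infty(U)$ is the inverse image of a closed subset of some $J_M(U)$. Its irreducible components and its codimension are read off from that subset. For $C$ irreducible, $\ord_C(g)$ denotes the order of a function $g$ along a general arc of $C$. The order of $g$ along any arc of $C$ on which it is defined is at least $\ord_C(g)$.

By a \emph{divisorial valuation} we mean a valuation $v=\lambda\cdot\ord_E$, where $E$ is a divisor over $U$ and $\lambda$ is a positive integer. We set $A(v)=\lambda A(E)$. The following correspondence was proved in \cite{ELM} over the complex numbers, and in \cite{Zhu} over any perfect field.

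\begin{theoremnn}[Ein--Lazarsfeld--Musta\c{t}\u{a}, Zhu]
If $C\subseteq J_\infty(U)$ is an irreducible closed cylinder whose image in $U$ is not dense, then $\ord_C$ is a divisorial valuation and $A(\ord_C)\le\codim C$. Conversely, for every divisor $E$ over $U$ there is such a cylinder with $\ord_C=\ord_E$ and $\codim C=A(E)$.
\end{theoremnn}

We use it to restrict a valuation to the members of a flag. Each step is the dimension count by which Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY} proved inversion of adjunction.

\begin{proposition}\label{flag}
Let $E$ be a divisor over $U$ whose center has dimension $s$, and let $P$ be a closed point of the center. Let $\ell_1,\dots,\ell_n$ be local coordinates at $P$, and put $U_j=\{\ell_1=\dots=\ell_j=0\}$. Then there are divisorial valuations $v_j$ on $U_j$, centered at $P$, for $0\le j\le n-1$, with the following properties. Write
\[ w_j=v_j(\ell_{j+1})\ge1, \qquad B_j=A(E)+s-(w_0+\dots+w_{j-1}). \]
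\begin{enumerate}
\item[(a)] $v_j(g|_{U_j})\ge\ord_E(g)$ for every $g\in\OO_{U,P}$.
\item[(b)] $A(v_j)\le B_j$ and $w_j+\dots+w_{n-1}\le B_j$.
\item[(c)] If $h_1,\dots,h_{n-j}$ is a system of parameters of $\OO_{U_j,P}$, then
\[ \length\,\OO_{U_j,P}/(h_1,\dots,h_{n-j}) \ \ge \ \frac{v_j(h_1)\cdots v_j(h_{n-j})}{w_j\cdots w_{n-1}}. \]
\end{enumerate}
\end{proposition}

\begin{proof}
After shrinking $U$ we may suppose that the $U_j$ are smooth and irreducible, with $U_n=\{P\}$. Call a closed cylinder \emph{conical} if it is stable under the action of $k^*$ that rescales the parameter of an arc. The components of a conical cylinder are conical. Moreover, a conical cylinder contains, along with any arc, the constant arc with the same origin.

Take the cylinder attached to $E$ by the theorem, and let $C$ be the closure of the union of its translates under $k^*$. Then $C$ is irreducible and conical, $\ord_C=\ord_E$, and $\codim C\le A(E)$. It dominates the center of $E$, and so it contains the constant arc at $P$. Let $C_0$ be a component of the fibre of $C$ over $P$. By the theorem on fibre dimensions, $\codim C_0\le A(E)+s=B_0$.

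Suppose that $j<n$, and that we have found an irreducible conical cylinder $C_j\subseteq J_\infty(U_j)$ lying over $P$, with $\codim C_j\le B_j$. Put $v_j=\ord_{C_j}$. This is a divisorial valuation centered at $P$, and $A(v_j)\le B_j$. Choose $M\ge w_j$ such that $C_j$ is the inverse image of a subvariety $C'\subseteq J_M(U_j)$. Now $J_M(U_{j+1})$ has codimension $M+1$ in $J_M(U_j)$, where it is defined by the $M+1$ coefficients of the pull-back of $\ell_{j+1}$. The first $w_j$ of these vanish on $C'$. The intersection $C'\cap J_M(U_{j+1})$ contains the constant jet, and each of its components has codimension at most $M+1-w_j$ in $C'$. Hence each component has codimension at most $B_j-w_j=B_{j+1}$ in $J_M(U_{j+1})$. We let $C_{j+1}$ be any component of $C_j\cap J_\infty(U_{j+1})$.

The inclusions $C\supseteq C_0\supseteq C_1\supseteq\cdots$ give (a). They also show that $v_{j+1}(g|_{U_{j+1}})\ge v_j(g)$ for $g\in\OO_{U_j,P}$ and $j<n-1$. The last step of the construction shows that $B_n\ge0$, which completes the proof of (b).

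For (c), let $I^j_\lambda\subseteq\OO_j=\OO_{U_j,P}$ be the ideal of all $g$ with $v_j(g)\ge\lambda$. Multiplication by $\ell_{j+1}$ gives an exact sequence
\[ 0\lra\OO_j/I^j_{\lambda-w_j}\lra\OO_j/I^j_\lambda\lra\OO_j/(I^j_\lambda,\ell_{j+1})\lra0. \]
Its last term surjects onto $\OO_{j+1}/I^{j+1}_\lambda$ if $j<n-1$, and it equals $k$ if $j=n-1$ and $\lambda>0$. By descending induction on $j$,
\[ \length\,\OO_j/I^j_\lambda \ \ge \ \#\big\{\,u\in\NN^{n-j} \mid u_1w_j+\dots+u_{n-j}w_{n-1}<\lambda\,\big\}. \]
On the other hand, $I^j_\lambda$ contains every monomial $h^u$ with $\sum u_iv_j(h_i)\ge\lambda$. Therefore
\[ \length\,\OO_j/I^j_\lambda \ \le \ \length\big(\OO_j/(h_1,\dots,h_{n-j})\big)\cdot\#\big\{\,u\in\NN^{n-j}\mid \textstyle\sum u_iv_j(h_i)<\lambda\,\big\}. \]
Comparing the two estimates as $\lambda\to\infty$ yields (c).
\end{proof}

\begin{remark}
For $j=s=0$, parts (b) and (c), together with the inequality between the arithmetic and geometric means, recover the lower bound of \cite{dFEM2} for a multiplicity in terms of a log canonical threshold. For Theorem~\ref{ThmC} it is important that the same numbers $w_i$ occur in (b) and in (c), for all $j$ at once.
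\end{remark}

We turn to the Frobenius morphism $F$. Let $Y$ be an equidimensional Gorenstein scheme of finite type over $k$, and let $q=p^e$. Duality provides a trace map $\Tr:F^e_*\omega_Y\lra\omega_Y$. For an ideal sheaf $\frb\subseteq\OO_Y$ we define the ideal sheaf $\frb^{[1/q]}$ by
\[ \frb^{[1/q]}\cdot\omega_Y \ = \ \Tr\big(F^e_*(\frb\cdot\omega_Y)\big). \]
On the smooth locus, $\Tr$ is the $e$-th iterate of the Cartier operator, and its action on rational forms depends only on the function field. In local coordinates $z_1,\dots,z_\nu$, a function is uniquely of the form $g=\sum g_\alpha^qz^\alpha$ with $0\le\alpha_i<q$, and
\begin{equation}\label{cartier}
\Tr(g\,dz_1\wedge\dots\wedge dz_\nu) \ = \ g_{(q-1,\dots,q-1)}\,dz_1\wedge\dots\wedge dz_\nu.
\end{equation}
In particular, $\frb^{[1/q]}$ is trivial at a smooth closed point $x$ as soon as $\frb\not\subseteq\frm_x^{[q]}$.

Recall that the \emph{$F$-pure threshold} of a proper ideal $\fra$ in a regular local ring $(R,\frm)$ is
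\[ \fpt(\fra)\ =\ \lim_{q\to\infty}\tfrac1q\max\{\,l\mid\fra^l\not\subseteq\frm^{[q]}\,\}. \]
Takagi and Watanabe \cite[Proposition 4.5]{TW} proved that if $\fra$ is $\frm$-primary and $\dim R=\nu$, then its multiplicity satisfies $e(\fra)\ge(\nu/\fpt(\fra))^\nu$. We need only the case $\nu=2$. The first assertion below is a standard estimate, which goes back to \cite{HW}.

\begin{lemma}\label{trace}
Let $x$ be a smooth closed point of $Y$.
\begin{enumerate}
\item[(a)] If $v$ is a divisorial valuation centered at $x$, then
\[ v(\frb^{[1/q]})\ \ge\ v(\frb)/q-A(v). \]
\item[(b)] Suppose that $\fra=(g_1,g_2)$ defines near $x$ a subscheme of codimension two, whose multiplicity at $x$ is at most $m^2$. If $0\le l\le 2q/m-2$, then $(\fra^l)^{[1/q]}$ is trivial at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we may assume that $v=\ord_E$. Use \eqref{cartier} in coordinates at a general point of $E$, with $z_1$ an equation of $E$. It shows that
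\[ \ord_E(\Tr\theta)+1 \ \ge \ (\ord_E(\theta)+1)/q \]
for every rational form $\theta$ of top degree. A generator of $\omega_Y$ at $x$ has order $A(E)-1$ along $E$. Hence $v(\frb^{[1/q]})+A(E)\ge(v(\frb)+A(E))/q$, which implies (a).

For (b), the subscheme in question is Cohen--Macaulay. It therefore meets a general smooth surface germ through $x$ in a scheme whose length is its multiplicity. So the restriction $\bar\fra$ of $\fra$ to this surface satisfies $e(\bar\fra)\le m^2$, and thus $\fpt(\bar\fra)\ge2/m$. Suppose that $\fra^l\subseteq\frm_x^{[q]}$. Since $\bar\fra$ has two generators, for every power $q'$ of $p$ we have
\[ \bar\fra^{\,(l+1)q'}\ \subseteq\ (\bar\fra^{\,l})^{[q']}\ \subseteq\ \bar\frm_x^{[qq']}. \]
This gives $\fpt(\bar\fra)\le(l+1)/q<2/m$, a contradiction.
\end{proof}

\section{Multiplicities and pencils on complete intersections}

From now on $X\subset\PP^{n+r}$ is a smooth complete intersection of dimension $n\ge3$, defined by forms $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$. We assume that $\sum d_i=n+r$, so that $\omega_X\cong\OO_X(-1)$, and we put $D=d_1\cdots d_r$. Discarding linear equations only lowers $r$, so we also assume that all $d_i\ge2$. By the Grothendieck--Lefschetz theorem, $\OO_X(1)$ generates the Picard group of $X$.

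We shall use B\'ezout's theorem in the following form, valid over any field (see \cite[\S 12.3]{Fu}). Let $S$ be a projective scheme of pure dimension $\nu$, and let $x$ be an isolated point of its intersection with $\nu$ hypersurfaces, at which $S$ is regular. Then the length of the intersection at $x$, multiplied by the degree of the residue field of $x$, is at most $\deg S$ times the product of the degrees of the hypersurfaces.

In characteristic zero the next result is due to Pukhlikov \cite{Pu3} for hypersurfaces; see Suzuki \cite{Su} for complete intersections. We follow their construction, which takes iterated residual intersections with cones. In characteristic $p$ the ramification loci that occur need not be reduced. We deal with this by working over the function field of the space of vertices.

\begin{proposition}\label{mult}
Let $g_1,\dots,g_c$ be forms of degree $m$ defining a subscheme $Z$ of codimension $c$ in $X$. Then the locus of points $x$ with $\mult_xZ>m^c$ has dimension less than $cr$.
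\end{proposition}

\begin{proof}
Let $S\subseteq Z$ be an irreducible subvariety of dimension $cr$. We must show that $\mult_xZ\le m^c$ for general $x\in S$.

Put $V=k^{n+r+1}$. For $x\in V$, $u\in k^c$ and $\xi=(\xi_1,\dots,\xi_c)\in V^c$, set $z_0=x$ and $z_a=z_{a-1}+u_a\xi_a$. Consider the polynomials
\[ \Phi_{a,i} \ = \ \frac{f_i(z_a)-f_i(z_{a-1})}{u_a} \qquad (1\le a\le c,\ 1\le i\le r). \]
Each $\Phi_{a,i}$ is homogeneous of degree $d_i-1$ in $(x,u)$, and for $u=0$ it equals $df_i(x)\cdot\xi_a$. Let $\widehat S\subset\PP^{n+r+c}$ be the cone over $S$, with coordinates $[x:u]$. It has dimension $cr+c$ and the same degree as $S$. Consider the closed subschemes
\[ R=\{\Phi_{a,i}=0\text{ for all }a,i\}\ \subset\ \widehat S\times V^c, \qquad \Sigma=R\cap\{u=0\}. \]
Since $X$ is smooth, $\Sigma$ is a vector bundle over $S$: it consists of the pairs $(x,\xi)$ such that each $\xi_a$ is tangent at $x$ to the affine cone over $X$. So $\Sigma$ is integral, and $\dim\Sigma=\dim V^c$. At its generic point $\eta$, the $\Phi_{a,i}$ and the $u_a$ form a regular system of parameters on $\widehat S\times V^c$. Thus $R$ is smooth at $\eta$, and $u_1,\dots,u_c$ is a regular system of parameters of $\OO_{R,\eta}$. Near $\eta$, the vector $z_c$ defines a morphism $\rho:R\lra X$ extending the projection $\Sigma\lra S$. Put $W=\rho^{-1}(Z)$.

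We claim that $\OO_{W,\eta}$ has finite length. Let $y_1,\dots,y_b$ be a regular system of parameters of $\OO_{X,S}$. The initial ideal of the ideal of $Z$ defines a cone of codimension $c$ in the affine $b$-space over $k(S)$. The map induced by $\rho$ on associated graded rings sends $y_i$ to $\sum_au_a\,dy_i(\xi_a)$, and the elements $dy_i(\xi_a)\in k(\Sigma)$ are algebraically independent over $k(S)$. So this map is the restriction to a generic linear subspace of dimension $c$, which meets the cone only at the origin. The claim follows.

Next, let $x'$ be a general closed point of $\Sigma$, lying over $x\in S$. Near $x'$ the scheme $W$ is cut out in the Cohen--Macaulay scheme $R\times Z$ by the $n$ equations of the graph of $\rho$, and by the claim these form a regular sequence. Passing to the quotient by a regular sequence does not lower the multiplicity. Hence
\begin{equation}\label{lowerW}
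\length\,\OO_{W,\eta} \ = \ \mult_{x'}W \ \ge \ \mult_xZ.
\end{equation}

Finally, the fibres of $\Sigma\lra V^c$ are cut out on $S$ by $cr$ forms of positive degree, so they are non-empty. This map is therefore generically finite. Put $K=k(V^c)$ and $\delta=\prod(d_i-1)$. The forms $df_i(x)\cdot\xi_a$ cut out on $S_K$ the single reduced point $\eta$, and so
\[ [k(\Sigma):K] \ = \ \delta^c\deg S. \]
By the claim, $\eta$ is also an isolated point of the intersection of $\widehat S_K$ with the $cr+c$ hypersurfaces $\Phi_{a,i}=0$ and $g_a(z_c)=0$. B\'ezout's theorem over $K$ gives
\[ [k(\Sigma):K]\cdot\length\,\OO_{W,\eta} \ \le \ \delta^c\,m^c\deg S. \]
In view of \eqref{lowerW}, we obtain $\mult_xZ\le m^c$.
\end{proof}

We also need to know how multiplicities behave on hyperplane sections through a given point.

\begin{lemma}\label{bertini}
Let $Z\subset\PP^N$ be a Cohen--Macaulay subscheme of pure dimension $\nu\ge1$, and let $H$ be a general hyperplane through a fixed point $P$. Then $Z\cap H$ has pure dimension $\nu-1$, and $\mult_x(Z\cap H)=\mult_xZ$ for all but finitely many $x\in Z\cap H$.
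\end{lemma}

\begin{proof}
The first assertion is clear. Suppose that $H$ contains no component of the tangent cone to $Z$ at $x$. Then its equation is part of a system of parameters generating a reduction of $\frm_x$, and since $Z$ is Cohen--Macaulay the two multiplicities agree. Now each component of the tangent cone spans a linear space of dimension at least $\nu$. So the pairs $(x,H)$ such that $H$ contains such a component form a constructible set of dimension at most $\nu+(N-1-\nu)=N-1$. The hyperplanes through $P$ form a family of dimension $N-1$, so a general one occurs in only finitely many of these pairs.
\end{proof}

We can now construct the auxiliary forms. The regularity argument for global generation is that of Keeler \cite{Ke} and Schwede \cite{Sc}.

\begin{proposition}\label{aux}
Let $g_1,g_2$ be forms of degree $m$ defining a subscheme $Z$ of codimension two in $X$, and let $P\in Z$. Let $Y$ be the intersection of $X$ with $j$ general hyperplanes through $P$, where $2r-1\le j\le n-2$. For $q=p^e\ge m$ put
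\[ l=\lfloor 2q/m\rfloor-2, \qquad \frt_q=\big((g_1,g_2)^l\cdot\OO_Y\big)^{[1/q]}. \]
Then $\frt_q$ is trivial on a punctured neighbourhood of $P$ in $Y$, and $\frt_q(n+1)$ is generated by its global sections.
\end{proposition}

\begin{proof}
The scheme $Y$ is a complete intersection of dimension $\nu=n-j$, it is smooth near $P$, and $\omega_Y\cong\OO_Y(j-1)$. By Proposition~\ref{mult}, the locus where $Z$ has multiplicity greater than $m^2$ has dimension at most $2r-1\le j$. Applying Lemma~\ref{bertini} $j$ times, we see that $Z\cap Y$ has codimension two in $Y$, and has multiplicity at most $m^2$ outside a finite set. The first assertion now follows from Lemma~\ref{trace}(b) at points of $Z$, and from \eqref{cartier} at the other points.

The monomials of degree $l$ in $g_1,g_2$ exhibit $\frt_q\cdot\omega_Y$ as a quotient of a direct sum of copies of $\mathcal G=F^e_*(\omega_Y(-lm))$. For $1\le i\le\nu$ we have
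\[ H^i\big(Y,\mathcal G(\nu+2-i)\big) \ = \ H^i\big(Y,\omega_Y(q(\nu+2-i)-lm)\big) \ = \ 0. \]
Indeed, this holds for $i<\nu$ because $Y$ is a complete intersection, and for $i=\nu$ by duality, because $2q>lm$. By Castelnuovo--Mumford regularity, $\mathcal G(\nu+2)$ is globally generated. Hence so is $\frt_q\cdot\omega_Y(\nu+2)\cong\frt_q(n+1)$.
\end{proof}

The following statement reduces our problem to a numerical one.

\begin{theorem}\label{main}
Assume that $n\ge2r+1$. Let $\fra\subseteq\OO_X$ be generated by two forms $g_1,g_2$ of degree $m\ge1$ with no common component on $X$. Suppose that there is a divisor $E$ over $X$ with
\[ \ord_E(\fra) \ > \ m\,(A(E)-1). \]
Then there are positive real numbers $y_{2r-1},\dots,y_{n-1}$, with sum less than $1$, such that
\begin{equation}\label{key}
(1+\sigma_j)^{n-j-2} \ \le \ D\,(n+1)^{n-j-2}\;y_j\cdots y_{n-1}
\end{equation}
for $2r-1\le j\le n-2$, where $\sigma_j=\sum_{2r-1\le i<j}y_i$.
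\end{theorem}

\begin{proof}
Put $t=\ord_E(\fra)/m$, so that $t>A(E)-1\ge0$. The center of $E$ lies in the subscheme $Z$ defined by $\fra$, and so its dimension $s$ is at most $n-2$. Let $P$ be a general point of the center, let $\ell_1,\dots,\ell_n$ be general linear forms vanishing at $P$, and put $Y_j=X\cap\{\ell_1=\dots=\ell_j=0\}$. We identify forms with their local equations at $P$. Let $v_j$, $w_j$ and $B_j$ be given by Proposition~\ref{flag}.

We show first that $s\le r-1$. Otherwise, Proposition~\ref{mult} with $c=1$ shows that the divisor of $g_1$ has multiplicity at most $m$ at $P$. Then $g_1$ vanishes to order at most $m$ at $P$ on the general curve $Y_{n-1}$. Since $v_{n-1}=w_{n-1}\cdot\ord_P$ and all $w_i\ge1$, we get
\[ t \ \le \ \frac{v_{n-1}(g_1)}{m} \ \le \ w_{n-1} \ \le \ A(E)+s-(n-1) \ \le \ A(E)-1, \]
a contradiction. It follows that
\[ B_{2r-1} \ \le \ A(E)+(r-1)-(2r-1) \ \le \ A(E)-1 \ < \ t. \]
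Set $y_i=w_i/t$. By Proposition~\ref{flag}(b), the sum of $y_{2r-1},\dots,y_{n-1}$ is less than $1$. Moreover, for $j\ge2r-1$ we have
\begin{equation}\label{gain}
2t-B_j \ = \ 2t-B_{2r-1}+t\sigma_j \ > \ t\,(1+\sigma_j).
\end{equation}

Fix $j$ with $2r-1\le j\le n-2$, and consider the ideal $\frt_q$ of Proposition~\ref{aux} on $Y_j$. Since $v_j(g_i)\ge mt$ and $A(v_j)\le B_j$, Lemma~\ref{trace}(a) gives
\[ v_j(\frt_q) \ \ge \ \frac{lm}{q}\,t-B_j. \]
As $q$ grows, $lm/q$ tends to $2$. By \eqref{gain} we can therefore fix $q$ such that $v_j(\frt_q)\ge t(1+\sigma_j)$.

Let $h_1,\dots,h_{n-j-2}$ be general sections of $\frt_q(n+1)$. They vanish at $P$, but the linear system they belong to has no other base point near $P$. As $Z\cap Y_j$ has dimension $n-j-2$, the elements $g_1,g_2,h_1,\dots,h_{n-j-2}$ form a system of parameters of $\OO_{Y_j,P}$. Let $\lambda$ be the colength of the ideal they generate. Proposition~\ref{flag}(c) and B\'ezout's theorem give
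\[ \frac{(mt)^2\,\big(t(1+\sigma_j)\big)^{n-j-2}}{w_j\cdots w_{n-1}} \ \le \ \lambda \ \le \ D\,m^2\,(n+1)^{n-j-2}, \]
and this is \eqref{key}.
\end{proof}

\section{Applications to birational rigidity}

We keep the notation and assumptions of \S 2.

\bigskip

\noindent\textit{Mobile linear systems.} We begin by showing that in the cases of interest the inequalities \eqref{key} have no solution. In the usual terminology, this says that $(X,\frac1m\mathcal M)$ is canonical for every linear system $\mathcal M\subseteq|\OO_X(m)|$ without fixed components.

\begin{corollary}\label{canonical}
Assume that $r=1$ or that $n\ge250\,r$. If $\fra\subseteq\OO_X$ is generated by two forms of degree $m\ge1$ with no common component on $X$, then
\[ \ord_E(\fra) \ \le \ m\,(A(E)-1) \]
for every divisor $E$ over $X$.
\end{corollary}

\begin{proof}
Suppose not, and let the $y_i$ be as in Theorem~\ref{main}.

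Assume first that $r=1$, so that $D=n+1$. Since $y_1+\dots+y_{n-1}<1$, we have $y_1\cdots y_{n-1}<(n-1)^{-(n-1)}$. So \eqref{key} with $j=1$ gives
\[ (n-1)^{n-1} \ < \ (n+1)^{n-2}. \]
For $n=3,4,5,6$ this reads $4<4$, $27<25$, $256<216$ and $3125<2401$, all of which are false. In general it says that $n+1<\big(1+\frac2{n-1}\big)^{n-1}$. The right-hand side is less than $8$, so this fails for $n\ge7$ as well.

Assume now that $n\ge250\,r$. Choose $i\in\{2r-1,2r\}$ such that $n-i=2\mu$ is even, and put $j=n-\mu$ and $\sigma=\sigma_j$. The inequality between the arithmetic and geometric means gives
\[ y_i\cdots y_{j-1}\le\Big(\frac{\sigma}{\mu}\Big)^{\mu}, \qquad y_j\cdots y_{n-1}\le\Big(\frac{1-\sigma}{\mu}\Big)^{\mu}. \]
Put $\alpha=D^{1/\mu}$ and $\beta=(n+1)/(2\mu)$. Since $1+\sigma_j\le n+1$, the inequalities \eqref{key} remain true if both exponents are increased by $2$. Using them for the indices $j$ and $i$, and taking $\mu$-th roots, we find
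\begin{equation}\label{two}
\frac{1+\sigma}{1-\sigma}\ \le\ 2\alpha\beta \qquad\text{and}\qquad 1\ \le\ 4\sigma(1-\sigma)\cdot\alpha\beta^2.
\end{equation}
Now $\beta\le(n+r)/(n-2r)\le251/248<1.013$. Also $D\le(1+n/r)^r$, and the function $(1+x)^{1/x}$ is decreasing, so $D^{1/n}\le251^{1/250}$. Hence $\alpha\le251^{2\beta/250}<1.047$. It follows that $2\alpha\beta<2.125$ and $\alpha\beta^2<1.075$. The first inequality in \eqref{two} then gives $\sigma<0.36$, so that $4\sigma(1-\sigma)<0.9216$. Since $0.9216\cdot1.075<1$, this contradicts the second inequality.
\end{proof}

\bigskip

\noindent\textit{Birational maps.} Superrigidity follows from Corollary~\ref{canonical} by the classical Noether--Fano argument (see \cite{Co}, \cite{Ko}). We give the details, in order to make clear that no resolution of singularities is needed.

\begin{proof}[Proof of Theorems~\ref{ThmA} and~\ref{ThmC}]
Let $\phi:X'\lra T$ be a Mori fibre space, and let $\chi:X\dashrightarrow X'$ be birational. Choose an integer $a>0$ and an ample divisor $H_T$ on $T$ such that $L=-aK_{X'}+\phi^*H_T$ is very ample. (If $T$ is a point, $H_T=0$.) The birational transform of $|L|$ is a linear system in some $|\OO_X(m)|$, without fixed components. Let $\frb$ be its base ideal. Applying Corollary~\ref{canonical} to two general members, we see that $\ord_E(\frb)\le m(A(E)-1)$ for every divisor $E$ over $X$.

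Let $W$ be the normalization of the graph of $\chi$, with projections $\pi:W\lra X$ and $\pi':W\lra X'$. Since $\omega_X\cong\OO_X(-1)$, we have
\[ K_W+\tfrac1m\pi'^*L \ \sim_\QQ \ \Delta \ =_{\text{def}} \ \sum_E\Big(A(E)-1-\frac{\ord_E(\frb)}{m}\Big)E, \]
the sum being over the $\pi$-exceptional prime divisors. The divisor $\Delta$ is effective and $\pi$-exceptional, so no positive multiple of it moves.

Pushing forward to $X'$, we see that $(1-\frac am)K_{X'}+\frac1m\phi^*H_T$ is $\QQ$-linearly equivalent to the effective divisor $\pi'_*\Delta$. Intersecting with a curve that is contracted by $\phi$ and not contained in this divisor, we get $a\ge m$.

Write $K_W=\pi'^*K_{X'}+\Delta'$. Since $X'$ is terminal, $\Delta'$ is effective and contains every $\pi'$-exceptional divisor. We have
\[ \Delta \ \sim_\QQ \ \Delta'+\pi'^*\Big(\tfrac1a\phi^*H_T+\big(\tfrac1m-\tfrac1a\big)L\Big). \]
As no multiple of $\Delta$ moves, this forces $a=m$ and $\dim T=0$, and then $\Delta=\Delta'$. Thus every $\pi'$-exceptional divisor is $\pi$-exceptional.

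Conversely, suppose that some prime divisor $E$ is $\pi$-exceptional but not $\pi'$-exceptional. Since $X'$ is $\QQ$-factorial of Picard number one, $\pi'_*E$ is ample. Then $\pi'^*\pi'_*E$ is big and is supported on $\pi$-exceptional divisors, which is impossible. So $\chi$ is an isomorphism in codimension one, and it identifies the anticanonical rings of $X$ and $X'$. Both anticanonical divisors being ample, $\chi$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorB}]
Since $X$ is itself a Mori fibre space over a point, its birational automorphisms are biregular. They form a finite group by the theorem of Matsumura and Monsky \cite{MM}.

Suppose that $X$ is birational to $T\times\PP^1$, where $T$ is a smooth variety, not necessarily complete. Write a non-constant rational function on $T$ as $g_1/g_2$, where $g_1,g_2$ are forms of some degree $m\ge1$ with no common component on $X$. Since $\omega_X^{\otimes m}\cong\OO_X(-m)$, we may view $1/g_2$ as a rational $m$-canonical form. Let $E$ be a prime divisor on $T\times\PP^1$ dominating $T$. Then $\ord_E(g_1)=\ord_E(g_2)$, so Corollary~\ref{canonical} shows that our form has order
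\[ m\,(A(E)-1)-\ord_E(g_2) \ \ge \ 0 \]
along $E$. It therefore restricts to a non-zero section of a line bundle of degree $-2m$ on the generic fibre $\PP^1_{k(T)}$, which is absurd.
\end{proof}

\begin{remark}
The same argument shows that the complete intersections of Theorem~\ref{ThmC} are not ruled.
\end{remark}

We close by pointing out that Theorem~\ref{ThmA} applies to some varieties that are known to be unirational.

\begin{example}
Let $p=2$, let $q\ge4$ be a power of $2$, and let $X\subset\PP^{q+1}$ be the Fermat hypersurface of degree $q+1$. Shioda and Katsura \cite{SK} proved that a Fermat hypersurface of positive even dimension is unirational if some power of $p$ is congruent to $-1$ modulo its degree. This applies to $X$. So in characteristic two there are smooth hypersurfaces of arbitrarily large dimension that are both unirational and birationally superrigid.
\end{example}

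\end{document}
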